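# The Holroyd–Talbot and Borg conjectures hold asymptotically

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal D$ be a hereditary family whose maximal members all have size at least $n$. Borg conjectured that if $n\ge 2k$, then some largest intersecting family of $k$-sets in $\mathcal D$ is a star. This is the uniform analogue of Chvátal's conjecture. It contains the Erdős–Ko–Rado theorem and the Holroyd–Talbot conjecture on independent sets of graphs. The best previous general result required $n\ge Ck\log k$. We prove the conclusion, with stars as the only extremal families, for $n\ge 2k+Ck^{3/4}(\log k)^{1/4}$. The constant $2$ is best possible. The result extends to all $k$-uniform hypergraphs of minimum positive codegree at least $k+Ck^{3/4}(\log k)^{1/4}$. At the exact threshold $n=2k$ we prove a sharp cross-intersection inequality, which settles a conjecture of Kamat.

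## 1. Introduction

All families consist of subsets of a finite set $V$. A family is *intersecting* if any two of its members meet, and *hereditary* if it is closed under taking subsets. A *star* of a family consists of all its members that contain a fixed element. We write $\mathcal D^{(k)}$ for the family of $k$-sets in $\mathcal D$, and $T+v$, $T-v$ for $T\cup\{v\}$, $T\setminus\{v\}$.

Chvátal conjectured that some largest intersecting subfamily of a hereditary family is a star. This conjecture motivated the spectral correlation inequality of Chang, Liu and Liu [4], and the same authors later proved it [5]. Keevash [11] proved Kahn's strengthening, and Ellis, Filmus and Friedgut [6] gave a short spectral proof. These results generalize the non-uniform Erdős–Ko–Rado bound $2^{n-1}$. The corresponding generalization of the uniform bound $\binom{n-1}{k-1}$ has remained open.

**Conjecture** (Borg [3]). *If every maximal member of a hereditary family $\mathcal D$ has size at least $n\ge2k$, then some largest intersecting subfamily of $\mathcal D^{(k)}$ is a star.*

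When $\mathcal D$ is the family of independent sets of a graph, this is the 2005 conjecture of Holroyd and Talbot [8]. It has been verified for many special classes of graphs; see the survey [9]. In general, Borg [3] proved the conclusion for $n\ge Ck^3$. The best known result is due to Kupavskii [12], who proved it when $n\ge 2^{13}k\log_2(2k)$ and $n\ge2^{19}k\log_2^2(n/k)$. To my knowledge no bound linear in $k$ was known, even for independent sets of graphs.

**Theorem 1.1.** *There is an absolute constant $C$ with the following property. Let $k\ge2$ and*
$$n\ge 2k+Ck^{3/4}(\log k)^{1/4}.\tag{1}$$
*If every maximal member of a nonempty hereditary family $\mathcal D$ has size at least $n$, then every largest intersecting subfamily of $\mathcal D^{(k)}$ is a star.*

The conclusion fails for $\mathcal D=2^{[2k-1]}$. So Theorem 1.1 determines the threshold in both conjectures asymptotically. It does not settle the window between $2k$ and (1), and we do not treat Borg's conjecture for $t$-intersecting families with $t\ge 2$.

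We prove a more general statement. For integers $n\ge k\ge1$, call a probability measure $\nu$ on $\binom Vk$ **$n$-wide** if
$$(n-k+1)\,\nu(R+v)\le\sum_{u\notin R}\nu(R+u)\qquad\text{for all }R\in\tbinom V{k-1},\ v\notin R.\tag{2}$$
The uniform measure on a $k$-uniform hypergraph is $n$-wide exactly when every $(k-1)$-set that lies in an edge lies in at least $n-k+1$ edges. In the terminology of [1], the minimum positive codegree is at least $n-k+1$. This holds for $\mathcal D^{(k)}$ in Theorem 1.1, which therefore follows from part (i) below.

**Theorem 1.2.** *Let $k\ge2$, let $\nu$ be an $n$-wide measure on $\binom Vk$, and put*
$$\delta=\max_{v\in V}\nu(\{B:v\in B\}).$$
*Let $\mathcal A\subseteq\operatorname{supp}\nu$ be intersecting.*

*(i) If (1) holds, then $\nu(\mathcal A)\le\delta$, with equality only if $\mathcal A$ is a star of $\operatorname{supp}\nu$.*

*(ii) For every $\xi>0$ there is $K=K(\xi)$ such that $n\ge2k+K\sqrt k$ implies $\nu(\mathcal A)\le(1+\xi)\delta$.*

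One ingredient holds at the exact threshold.

**Theorem 1.3.** *Any two $2k$-wide measures $\nu,\nu'$ on $\binom Vk$ have a coupling $(X,Y)$ with $X\cap Y=\varnothing$ almost surely.*

Call $\mathcal A,\mathcal B$ *cross-intersecting* if every member of $\mathcal A$ meets every member of $\mathcal B$. The events $X\in\mathcal A$ and $Y\in\mathcal B$ are then disjoint. Hence, if all maximal members of $\mathcal D$ have size at least $2k$, any cross-intersecting $\mathcal A,\mathcal B\subseteq\mathcal D^{(k)}$ satisfy
$$|\mathcal A|+|\mathcal B|\le|\mathcal D^{(k)}|.$$
Kamat [10] conjectured this for independent sets of graphs, and proved it for chordal graphs and cycles. The case $\mathcal A=\mathcal B$ is a uniform analogue of Berge's theorem [2].

**Method.** The spectral argument of [5, 6] applies to weights that decrease under inclusion, and a weight on a single layer is not of this kind. Passing to lower layers does not suffice, because an intersecting family of $k$-sets need not extend to them.

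We show that a sample of $\nu$ can be placed, with high probability, inside a slightly noisy copy of a sample from a decreasing weight. We then apply the spectral argument separately for each value of the noise. The main difficulty is that all errors must be small relative to $\delta$, which can be arbitrarily small. We achieve this by adapting the conditional variance argument of Schramm and Steif [14]. Families extremely close to a star are handled by Theorem 1.3.

**Notation and standard tools.** Let $\mu_q$ be the product measure of density $q$ on $2^V$, and let $\mu=\mu_{1/2}$. Put $\chi_v(T)=1$ if $v\in T$ and $\chi_v(T)=-1$ otherwise. Let $\chi_S=\prod_{v\in S}\chi_v$, and write $f=\sum_S\hat f(S)\chi_S$. Norms of functions on $2^V$ refer to $\mu$. An *upset* is a family closed under taking supersets. Constants in $O(\cdot)$ are absolute. We use two theorems, both in [13].

* **Bonami–Beckner.** For all $f:2^V\to\mathbb R$, we have $\sum_S2^{-|S|}\hat f(S)^2\le\|f\|_{3/2}^2$.
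* **Friedgut–Kalai–Naor (FKN)** [7]. For every $h:2^V\to\{\pm1\}$ there are $v\in V$ and $\sigma\in\{\pm1\}$ with $\mu(h\ne\sigma\chi_v)=O\big(\sum_{|S|\ne1}\hat h(S)^2\big)$.

## 2. Wide measures

An $n$-wide measure is also $n'$-wide for $k\le n'\le n$. Part (a) of the next lemma is a weighted form of a double count in [12].

**Lemma 2.1.** *Let $\nu$ be $n$-wide on $\binom Vk$, with $n>k$, and let $B\sim\nu$. The following hold whenever the conditioning event has positive probability.*

*(a) If $|T|<k$ and $v\notin T$, then $\mathbb P(v\in B\mid T\subseteq B)\le\dfrac{k-|T|}{n-|T|}$.*

*(b) Conditioned on $v\notin B$, or on $v\in B$ when $k\ge2$, the law of $B-v$ is $(n-1)$-wide.*

*Proof.* Put $d=n-k+1$. Summing (2) over all $R\supseteq T$ with $v\notin R$ gives
$$d\,\mathbb P(T+v\subseteq B)\le\mathbb P(T+v\subseteq B)+(k-|T|)\,\mathbb P(T\subseteq B,\ v\notin B).$$
This rearranges to (a).

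For the conditioning $v\in B$, apply (2) to the sets $R\ni v$. For the conditioning $v\notin B$, fix $R\not\ni v$ and let $\Sigma$ be the right side of (2). Removing the term $u=v$ leaves a sum of at least $\Sigma(d-1)/d$, and each remaining term is at most $\Sigma/d$. ∎

### The growth process

Let $(X_1,\dots,X_k)$ be a uniformly random ordering of $B\sim\nu$, and let $\nu_\ell$ be the law of $\{X_1,\dots,X_\ell\}$. For $\ell<k$ and $T\in\operatorname{supp}\nu_\ell$, define
$$a_v(T)=(n-\ell)\,\mathbb P\big(X_{\ell+1}=v\mid\{X_1,\dots,X_\ell\}=T\big).$$
Then $\sum_va_v(T)=n-\ell$, and $a_v(T)\le1$ by Lemma 2.1(a). In particular, by exchangeability,
$$\nu_{\ell+1}(T+v)\le\frac{\ell+1}{n-\ell}\,\nu_\ell(T)\qquad(v\notin T).\tag{3}$$
Set $a_v(T)=0$ when $|T|=k$.

Give each vertex an independent Poisson clock of rate $1$. The *growth process* $(U_t)_{t\ge0}$ starts from a set $U_0$ independent of the clocks. When $v$ rings and the current set is $U$, we add $v$ with probability $a_v(U)$, and otherwise reject the ring. We always assume that, given $L=|U_0|$, the set $U_0$ has law $\nu_L$. We need two properties.

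**(G1)** List $U_0$ in uniformly random order, followed by the added vertices. This list is a copy of $(X_1,\dots,X_k)$, independent of $L$ and of the times of the additions. Moreover, $|U_s|$ has the law of $\min\{k,\ L+\mathrm{Bin}(n-L,1-e^{-s})\}$.

Indeed, the total rate of additions at size $\ell<k$ is $n-\ell$, whatever the current set is, and the added vertex has the conditional law of $X_{\ell+1}$.

**(G2)** Given the trajectory $(U_t)_{t\ge 0}$, the rejected rings at different vertices are independent Poisson processes with intensities $1-a_v(U_t)$. Moreover,
$$\mathbb E\int_0^sa_v(U_t)\,dt=\mathbb P(v\in U_s\setminus U_0).$$

Indeed, accepted and rejected rings at $v$ occur at rates $a_v(U_t)$ and $1-a_v(U_t)$. Rejected rings do not change the state, so they may be sampled after the trajectory.

Now start from $U_0=\varnothing$ and choose $s$ with $1-e^{-s}=q$. The set $U_s$ is contained in the set of vertices that have rung by time $s$, which has law $\mu_q$. So (G1) gives, for every upset $\mathcal U$,
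$$\mu_q(\mathcal U)\ge\mathbb P\big(\mathrm{Bin}(n,q)\ge k\big)\,\nu(\mathcal U).\tag{4}$$

## 3. Proof of Theorem 1.3

Define a continuous-time Markov chain on $\operatorname{supp}\nu$. From $X$, it replaces $x\in X$ by $u\notin X$ at rate
$$r_X(x,u)=\frac{\nu(X-x+u)}{\sum_{z\notin X-x}\nu(X-x+z)}.$$
The chain is reversible with respect to $\nu$. By (2) with $n=2k$,
$$r_X(x,u)\le\frac1{k+1},\qquad\sum_{u\notin X}r_X(x,u)\ge\frac k{k+1}.\tag{5}$$
Define $r'_Y$ from $\nu'$ in the same way.

All members of the support that contain a given $(k-1)$-set lie in one communicating class. So conditioning on a class preserves (2). By decomposing both measures into classes, we may assume that both chains are irreducible.

The set $\Omega$ of disjoint pairs in $\operatorname{supp}\nu\times\operatorname{supp}\nu'$ is nonempty. Indeed, if $x\in X\cap Y$, then $X-x$ has at least $k+1$ extensions in $\operatorname{supp}\nu$. One of them adds a vertex outside $Y$, and this reduces $|X\cap Y|$.

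We couple the two chains so that they stay in $\Omega$. Fix $(X,Y)\in\Omega$. For $x\in X$ and $y\in Y$, put $c_{xy}=r_X(x,y)$ and $c'_{xy}=r'_Y(y,x)$. By (5), for each $y\in Y$,
$$\sum_{x\in X}(c_{xy}-c'_{xy})_+\le\frac k{k+1}-\sum_{x\in X}c'_{xy}\le\sum_{z\notin X\cup Y}r'_Y(y,z).\tag{6}$$
The symmetric inequality holds for each $x\in X$. The joint chain has the following moves.

1. At rate $\min(c_{xy},c'_{xy})$, exchange $x$ and $y$.
2. Perform the move $x\to y$ of $X$, at its remaining rate $(c_{xy}-c'_{xy})_+$, together with a move $y\to z$ of $Y$ with $z\notin X\cup Y$. By (6), the latter moves have enough total rate to serve all $x$.
3. Symmetrically, match the remaining rate of each move $y\to x$ of $Y$ with moves $x\to z$ of $X$, where $z\notin X\cup Y$.
4. All unused rate belongs to moves that add a vertex outside $X\cup Y$. Perform these moves alone.

Every move preserves disjointness, and each coordinate moves at exactly its original rates. Take any stationary distribution of this finite chain. Its marginals are stationary for the two irreducible chains, so they are $\nu$ and $\nu'$. ∎

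## 4. The spectral inequality

For $w:2^V\to[0,\infty)$, write $w(\mathcal U)=\sum_{T\in\mathcal U}w(T)$ and
$$m_w(S)=\sum_{T\subseteq V}\min\{w(T),w(T\triangle S)\}.$$
The next lemma is a weighted form of the argument of Chang, Liu and Liu [5], as presented by Ellis, Filmus and Friedgut [6].

**Lemma 4.1.** *Let $w$ be nonincreasing under inclusion, and let $\mathcal U,\mathcal U'$ be cross-intersecting upsets. Suppose that $f:2^V\to\mathbb R$ equals $a$ on $\mathcal U$ and equals $a'$ on $\{V\setminus T:T\in\mathcal U'\}$. Then*
$$a^2w(\mathcal U)+a'^2w(\mathcal U')\le\sum_S\hat f(S)^2m_w(S).$$

*Proof.* By integrating over the level sets $\{w>t\}$, we may assume that $w=1_{\mathcal D}$ with $\mathcal D$ hereditary. Let $E=\operatorname{span}\{\chi_T:T\in\mathcal D\}$. Let $H:E\to E$ be multiplication by $f$ followed by orthogonal projection. Its matrix is $(\hat f(T\triangle T'))_{T,T'\in\mathcal D}$, so the right side is $\operatorname{tr}H^2$.

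The functions $x\mapsto1\{A\subseteq x\}$ with $A\in\mathcal U\cap\mathcal D$ lie in $E$ and are eigenvectors with eigenvalue $a$. The functions $x\mapsto1\{A\cap x=\varnothing\}$ with $A\in\mathcal U'\cap\mathcal D$ lie in $E$ and are eigenvectors with eigenvalue $a'$. Each list is linearly independent, and the two lists have disjoint supports by cross-intersection. Since $H$ is symmetric, the inequality follows. ∎

**Lemma 4.2.** *Let $0<\rho\le1$. Suppose that $w(T+v)\le\rho w(T)$ whenever $v\notin T$, and that $\sum_{T\ni v}w(T)\le\delta$ for all $v$. Then $m_w(S)\le2\delta$ for $S\neq\varnothing$, and*
$$m_w(S)\le2\delta\Big(1-\frac{1-\rho}4\Big)\qquad\text{for }|S|\ge3.$$

*Proof.* If $v\in S$, exactly one of $T$ and $T\triangle S$ contains $v$. This gives the first bound.

For the second, fix three elements of $S$, and let $w_j$ be the total weight of the sets that contain exactly $j$ of them. Exactly one of $T$ and $T\triangle S$ contains at least two of them, so $m_w(S)\le2(w_2+w_3)$. The hypothesis gives $w_2\le\rho w_1$ and $3w_3\le w_2$. Averaging over the three stars,
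$$\delta\ge\frac{w_1}3+\frac{2w_2}3+w_3\ge(w_2+w_3)\Big(1+\frac{1/\rho-1}4\Big).$$
Hence $w_2+w_3\le4\rho\delta/(1+3\rho)\le\delta\big(1-(1-\rho)/4\big)$. ∎

## 5. Coupling a layer with a decreasing weight

In Sections 5–7, $\nu$ and $\delta$ are as in Theorem 1.2, and
$$k\ge3,\qquad 2k+2\le n\le3k,\qquad n=(2+\varepsilon)k,\qquad\rho=(1+\varepsilon)^{-1/2}.$$
Thus $2/k\le\varepsilon\le1$ and $1/2\le\rho\le1-\varepsilon/4$.

For $\zeta\in\{-1,0,1\}^V$, let $T^\zeta$ be obtained from $T$ by inserting all $v$ with $\zeta_v=1$ and deleting all $v$ with $\zeta_v=-1$. For $f:2^V\to\mathbb R$, put $f_\zeta(T)=f(T^\zeta)$. The mean of $f_\zeta$ under $\mu$ is
$$M_f=M_f(\zeta)=\sum_S\hat f(S)\prod_{v\in S}\zeta_v.$$

**Proposition 5.1.** *Fix $o\in V$ and $0<p\le1/8$, and put $\eta=3\exp(-\varepsilon^2pk/250)$. There are a weight $w$ and jointly distributed random variables $\mathbf T,\mathbf B,\zeta$ with the following properties.*

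*(i) The weight $w$ satisfies the hypotheses of Lemma 4.2, and $\mathbb P(\mathbf T=T)\le w(T)$ for all $T$.*

*(ii) The vector $\zeta$ is independent of $\mathbf T$, and $\zeta_o=0$. Its other coordinates are independent, with $\mathbb P(\zeta_v=1)=\mathbb P(\zeta_v=-1)=p$.*

*(iii) We have $\mathbf B\sim\nu$, and $o\in\mathbf B$ if and only if $o\in\mathbf T$. Moreover, $\mathbb P(\mathbf B\not\subseteq\mathbf T^\zeta\mid\mathbf B)\le\eta$.*

*(iv) For every $f:2^V\to\mathbb R$,*
$$\big\|\mathbb E[M_f\mid\mathbf B]-\hat f(\varnothing)\big\|_{L^2(\mathbb P)}\le12\sqrt{p\delta}\,\|f\|_{3/2}.$$

*Proof.* **Construction.** Sample $B_0\sim\nu$ and put $b=1\{o\in B_0\}$. Let $\nu^b$ be the law of $B_0-o$ given $b$. It is an $(n-1)$-wide measure on $(k-b)$-sets.

Independently sample $J\in\{0,\dots,k-1\}$, with probabilities $\pi_j$ proportional to $\rho^j$. Obtain $\mathbf T$ from $B_0$ by deleting a uniformly random $J$-subset of $B_0-o$.

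Let $Z\subseteq V-o$ contain each vertex independently with probability $p/(1-p)$. Run the growth process of $\nu^b$ on $V-o$, starting from $U_0=(\mathbf T-o)\setminus Z$. Let $\mathbf B$ be its final state, with $o$ added if $b=1$.

Define $s$ by $e^{-s}=1-p$. For $v\ne o$, set $\zeta_v=1$ if $v$ rings by time $s$. Set $\zeta_v=-1$ if $v\in Z$ and $v$ does not ring by time $s$. All other coordinates of $\zeta$ are $0$. Property (ii) is immediate.

**Proof of (i).** Put $w(T)=\mathbb P(\mathbf T=T)$ for $T\ne\varnothing$, and $w(\varnothing)=2$. Since $\mathbf T\subseteq B_0$, every star has weight at most $\delta$. The inequality $w(T+v)\le\rho w(T)$ is trivial unless $t=|T|$ lies in $[1,k-1]$.

For such $T$ and $v\ne o$, inequality (3) for $\nu^b$ gives
$$w(T+v)\le\frac{\pi_{k-t-1}}{\pi_{k-t}}\cdot\frac k{n-k}\,w(T)=\rho w(T).$$
For $v=o$, we have
$$w(T+o)=\frac{\pi_{k-t-1}\,\mathbb P(T+o\subseteq B_0)}{\binom{k-1}t},\qquad w(T)=\frac{\pi_{k-t}\,\mathbb P(T\subseteq B_0,\ o\notin B_0)}{\binom kt}.$$
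By Lemma 2.1(a), the first probability is at most $(k-t)/(n-k)$ times the second. Since $\binom kt/\binom{k-1}t=k/(k-t)$, we get the same bound.

**Proof of (iii).** Given $b$ and $|U_0|=\ell$, the set $U_0$ has law $\nu^b_\ell$. By (G1), $\mathbf B\sim\nu$. Let $G$ be the event that the growth finishes by time $s$. On $G$ we have $\mathbf B\subseteq\mathbf T^\zeta$. Given $b$, the event $G$ is independent of $\mathbf B$. So it suffices to show that $\mathbb P(G^c\mid b)\le\eta$.

Condition on $b$ and $J$, and put $\ell_0=k-b-J$. By (G1), the size evolves as in the following model, truncated at $k-b$. There are $n-1$ slots, of which $\ell_0$ are full. Each full slot is emptied with probability $p/(1-p)$, and then each empty slot is filled with probability $p$. The final number of full slots is $\ell_0-Y^-+Y^+$, where
$$Y^-\sim\mathrm{Bin}(\ell_0,p),\qquad Y^+\sim\mathrm{Bin}(n-1-\ell_0,p).$$
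Thus $G^c$ corresponds to $Y^+-Y^-<J$. Both means are at most $3pk$, and
$$\mathbb EY^+-\mathbb EY^-\ge p(n-1-2k)\ge\varepsilon pk/2.$$
Put $x=\varepsilon pk/6$. Failure requires $J>x$, or $Y^->\mathbb EY^-+x$, or $Y^+<\mathbb EY^+-x$. The first event has probability at most $\rho^x\le e^{-\varepsilon^2pk/24}$. By Bernstein's inequality, each of the other two has probability at most $e^{-\varepsilon^2pk/250}$.

**Proof of (iv).** Let $\mathcal H$ be the $\sigma$-field generated by $\mathbf T$, $Z\cap\mathbf T$ and the trajectory $(U_t)_{t\ge0}$. Then $\mathbf B$ is $\mathcal H$-measurable. By (G2), the coordinates of $\zeta$ are independent given $\mathcal H$. We show that they lose little variance under this conditioning.

For $v\ne o$, put $\tau_v=\int_0^sa_v(U_t)\,dt$ and $y=e^{\tau_v}-1$. Then $y\le2p$ and $y\le2\tau_v$. If $v\notin\mathbf T\cup\mathbf B$, the conditional probability that $v$ does not ring by time $s$ is $(1-p)(1+y)$. Hence
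$$\mathbb P(\zeta_v=1\mid\mathcal H)=p-(1-p)y,\qquad\mathbb P(\zeta_v=-1\mid\mathcal H)=p+py,$$
and
$$\operatorname{Var}(\zeta_v\mid\mathcal H)=2p-(1-2p)y-y^2\ge2p-y\ge2p-2\tau_v.$$
So for every $v\neq o$,
$$\operatorname{Var}(\zeta_v\mid\mathcal H)\ge2p(1-\theta_v),\qquad\text{where }\theta_v=\min\big\{1,\ 1\{v\in\mathbf T\cup\mathbf B\}+\tau_v/p\big\}.$$

Given $b$, the size of $U_s\setminus U_0$ is independent of $\mathbf B$ and has mean at most $3pk$. Given its size and $\mathbf B$, this set is a uniformly random subset of $\mathbf B-o$. By (G2),
$$\mathbb E\tau_v\le\frac{3pk}{k-1}\,\delta\le6p\delta.$$
Therefore $\mathbb E\theta_v\le8\delta$.

For $\ell\ge1$, let $F_\ell=\sum_S\hat f(S)\prod_{v\in S}\zeta_v$ and $W_\ell=\sum_S\hat f(S)^2$, where both sums run over the $\ell$-subsets of $V-o$. Then $\mathbb EF_\ell^2=(2p)^\ell W_\ell$. Expand $F_\ell$ in the centred variables $\zeta_v-\mathbb E[\zeta_v\mid\mathcal H]$. The coefficients of degree $\ell$ do not change, and distinct monomials are conditionally orthogonal. Thus
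$$\operatorname{Var}(F_\ell\mid\mathcal H)\ge\sum_S\hat f(S)^2\prod_{v\in S}\operatorname{Var}(\zeta_v\mid\mathcal H)\ge(2p)^\ell\sum_S\hat f(S)^2\Big(1-\sum_{v\in S}\theta_v\Big).$$
Taking expectations gives
$$\big\|\mathbb E[F_\ell\mid\mathcal H]\big\|_{L^2}^2=\mathbb EF_\ell^2-\mathbb E\operatorname{Var}(F_\ell\mid\mathcal H)\le8\delta\ell(2p)^\ell W_\ell.$$
Since $M_f-\hat f(\varnothing)=\sum_{\ell\ge1}F_\ell$, the triangle inequality, Cauchy–Schwarz and Bonami–Beckner give
$$\big\|\mathbb E[M_f\mid\mathcal H]-\hat f(\varnothing)\big\|_{L^2}^2\le\Big(8\delta\sum_{\ell\ge1}\ell(4p)^\ell\Big)\Big(\sum_{\ell\ge1}2^{-\ell}W_\ell\Big)\le128\,p\delta\,\|f\|_{3/2}^2.$$
Taking a further conditional expectation given $\mathbf B$ cannot increase the norm. ∎

## 6. The main estimate

Let $\mathcal A\subseteq\operatorname{supp}\nu$ be intersecting, and extend it to a maximal intersecting family $\mathcal M\subseteq2^V$. Then $\mathcal M$ is an upset that contains exactly one set from each complementary pair. So $h=2\cdot1_{\mathcal M}-1$ is increasing, and $\hat h(S)=0$ when $|S|$ is even.

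Choose $o\in V$ to minimize $\beta=\mu(h\ne\chi_o)$, and put
$$W=\sum_{|S|\ge3}\hat h(S)^2,\qquad\mathcal A_0=\{A\in\mathcal A:o\notin A\},\qquad\alpha=\nu(\mathcal A),\qquad\alpha_0=\nu(\mathcal A_0).$$
An increasing function is at least as close to $\chi_v$ as to $-\chi_v$. So the FKN theorem gives
$$\beta=O(W).\tag{7}$$
Let $\mathcal N=\{T:T-o\in\mathcal M\}$. This is an upset with $\mathcal A_0\subseteq\mathcal N\subseteq\mathcal M$. By complementation,
$$\mu(\mathcal N)=2\mu(\{T\in\mathcal M:o\notin T\})=\beta\le\tfrac12.$$
Apply Proposition 5.1 with this vertex $o$ and an arbitrary $p\in(0,1/8]$.

**Lemma 6.1.** *We have*
$$(1-4\eta)\alpha\le\delta\Big(1-\frac{\varepsilon W}{64}\Big)+2\,\mathbb E\big[M_h1\{\mathbf B\in\mathcal A\}\big].\tag{8}$$
*If $\eta\le1/8$, then also*
$$\alpha_0\le2000\,\beta\delta.\tag{9}$$

*Proof.* For fixed $\zeta$, let $\mathcal M_\zeta=\{T:T^\zeta\in\mathcal M\}$. The upsets $\mathcal M_\zeta$ and $\mathcal M_{-\zeta}$ are cross-intersecting. The function $h_\zeta$ equals $1$ on the first, and equals $-1$ on complements of members of the second. Apply Lemmas 4.1 and 4.2 to the mean-zero function $h_\zeta-M_h$:
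$$(1-M_h)^2w(\mathcal M_\zeta)+(1+M_h)^2w(\mathcal M_{-\zeta})\le2\delta\Big(1-\frac\varepsilon{16}\sum_{|S|\ge3}\widehat{h_\zeta}(S)^2\Big).$$

Now average over $\zeta$. The two terms on the left have equal means, because $\zeta$ has a symmetric law and $M_h(-\zeta)=-M_h(\zeta)$. Given $Q=\{v:\zeta_v\ne0\}$, the signs on $Q$ are uniform, so
$$\mathbb E\sum_{|S|\ge3}\widehat{h_\zeta}(S)^2=\sum_R\hat h(R)^2\,\mathbb P(|R\setminus Q|\ge3)\ge(1-2p)^3W\ge W/4.$$
Properties (i) and (ii) of Proposition 5.1 now give
$$\mathbb E\big[(1-M_h)^21\{\mathbf T^\zeta\in\mathcal M\}\big]\le\delta(1-\varepsilon W/64).$$
By (iii), and since $1-2M_h\le(1-M_h)^2\le4$, the left side is at least
$$\mathbb E\big[(1-M_h)^21\{\mathbf B\in\mathcal A\}\big]-4\eta\alpha\ge(1-4\eta)\alpha-2\,\mathbb E\big[M_h1\{\mathbf B\in\mathcal A\}\big].$$
This proves (8).

Next let $g=1_{\mathcal N}$, so that $0\le M_g\le1$ and $\mathbb EM_g=\beta$. Apply the same two lemmas to $g_\zeta-M_g$, with $\mathcal U'=\varnothing$:
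$$(1-M_g)^2\,w(\{T:T^\zeta\in\mathcal N\})\le2\delta\operatorname{Var}_\mu(g_\zeta)\le2\delta M_g.$$
Average as before. Then use $(1-x)^2\ge3/4-x$, together with (iv) and Cauchy–Schwarz:
$$\begin{aligned}2\delta\beta&\ge\mathbb E\big[(1-M_g)^21\{\mathbf B\in\mathcal A_0\}\big]-\eta\alpha_0\\&\ge\big(\tfrac34-\beta-\eta\big)\alpha_0-12\sqrt{p\delta\alpha_0}\,\beta^{2/3}\\&\ge\alpha_0/8-5\sqrt{\delta\beta\alpha_0}.\end{aligned}$$
Solving this quadratic inequality in $\sqrt{\alpha_0}$ gives (9). ∎

When $\mathcal A$ is at least as heavy as every star, we can sharpen the bound on the error in (8) by subtracting the star at $o$.

**Lemma 6.2.** *There is an absolute constant $C_1$ such that, if $\alpha\ge\delta$, then for every $p\in(0,1/8]$,*
$$\varepsilon\beta\le C_1\big(e^{-\varepsilon^2pk/250}+\sqrt p\,\beta^{7/6}\big).\tag{10}$$

*Proof.* By taking $C_1\ge24$, we may assume that $\eta\le1/8$. Let $\mathcal S=\{B\in\binom Vk:o\in B\}$. Since $\nu(\mathcal S)\le\alpha$, we have $\nu(\mathcal S\setminus\mathcal A)\le\alpha_0$. By (9),
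$$\nu(\mathcal A\triangle\mathcal S)\le4000\beta\delta.$$
The event $\mathbf B\in\mathcal S$ is determined by $\mathbf T$, so it is independent of $\zeta$. Hence $\mathbb E[M_h1\{\mathbf B\in\mathcal S\}]=0$.

Since $\zeta_o=0$, we have $M_h=M_{h-\chi_o}$. The function $h-\chi_o$ has mean zero, and $\|h-\chi_o\|_{3/2}=2\beta^{2/3}$. By Proposition 5.1(iv),
$$\begin{aligned}\mathbb E\big[M_h1\{\mathbf B\in\mathcal A\}\big]&=\mathbb E\big[M_{h-\chi_o}\,(1_{\mathcal A}-1_{\mathcal S})(\mathbf B)\big]\\&\le24\sqrt{p\delta}\,\beta^{2/3}\sqrt{4000\beta\delta}=O(\delta\sqrt p\,\beta^{7/6}).\end{aligned}$$
Insert this in (8), use $\alpha\ge\delta$, and divide by $\delta$. We obtain $\varepsilon W/64\le4\eta+O(\sqrt p\,\beta^{7/6})$. Now apply (7). ∎

## 7. Families very close to a star

Inequality (10) gives no information when $\beta$ is exponentially small in $\varepsilon^2k$. The next lemma excludes that case.

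**Lemma 7.1.** *If $\alpha\ge\delta$ and $\alpha_0>0$, then $\beta>0$ and $\log(1/\beta)=O(\varepsilon^{-1}\log^2k)$.*

*Proof.* Every member of $\mathcal A_0$ meets one fixed member of $\mathcal A_0$. So some vertex $i\ne o$ satisfies $\nu(\{A\in\mathcal A_0:i\in A\})\ge\alpha_0/k$. Put
$$\mathcal G=\{A-i:\ i\in A\in\mathcal A_0\},\qquad D(T)=\min_{G\in\mathcal G}|G\setminus T|.$$
For $B\sim\nu$, let $\sigma$ be the law of $B-i$ given $i\in B$ and $o\notin B$. By Lemma 2.1(b), it is an $(n-2)$-wide measure on $(k-1)$-subsets of $V\setminus\{o,i\}$. Also
$$\sigma(\mathcal G)\ge\frac{\alpha_0}{k\delta}.\tag{11}$$
We claim that
$$\Lambda:=\sum_T\sigma(T)(1+\varepsilon)^{-D(T)}\ge\frac1{2k}.\tag{12}$$

If $\mathbb P(o\in B)=0$, then $\alpha_0=\alpha\ge\delta$, and (12) follows from (11). Otherwise let $\sigma'$ be the law of $B-o$ given $o\in B$ and $i\notin B$. It is also $(n-2)$-wide. Let $\mathcal E$ be the family of sets disjoint from some member of $\mathcal G$.

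If $o\in B$, $i\notin B$ and $B-o\in\mathcal E$, then $B$ is disjoint from a member of $\mathcal A_0$, so $B\notin\mathcal A$. By Lemma 2.1(a), $\mathbb P(i\notin B\mid o\in B)\ge1/2$. Therefore
$$\delta\le\alpha\le\delta\big(1-\sigma'(\mathcal E)/2\big)+\alpha_0.$$
Together with (11), this gives $\sigma'(\mathcal E)\le2k\,\sigma(\mathcal G)$.

Now tilt $\sigma$ towards $\mathcal G$ by setting
$$\tilde\sigma(T)=\Lambda^{-1}\sigma(T)(1+\varepsilon)^{-D(T)}.$$
The measure $\sigma$ satisfies (2) with coefficient $(n-2)-(k-1)+1=(1+\varepsilon)k$. Among the one-point extensions of a fixed set, the values of $D$ differ by at most $1$. So $\tilde\sigma$ satisfies (2) with coefficient $k$; that is, it is $2(k-1)$-wide. By Theorem 1.3, $\tilde\sigma$ and $\sigma'$ have a disjoint coupling. Hence
$$\sigma(\mathcal G)/\Lambda=\tilde\sigma(\mathcal G)\le\sigma'(\mathcal E)\le2k\,\sigma(\mathcal G),$$
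which proves (12).

Let $j=\lceil\log(4k)/\log(1+\varepsilon)\rceil$. By (12), $\sigma(D\le j)\ge1/(4k)$. Put $q=k/n$, so that $q\ge(k-1)/(n-2)$. A binomial variable with integer mean has that mean as its median. Hence $\mathbb P(\mathrm{Bin}(n-2,q)\ge k-1)\ge1/2$. Since $\{D\le j\}$ is an upset, (4) gives
$$\mu_q(D\le j)\ge\frac1{8k}.$$

A uniformly random set is the union of independent samples from $\mu_q$ and $\mu_{q'}$, where
$$q'=\frac{1/2-q}{1-q}=\frac{\varepsilon}{2(1+\varepsilon)}\ge\frac\varepsilon4.$$
If the first sample has $D\le j$, the second completes it to a superset of a member of $\mathcal G$ with probability at least $(\varepsilon/4)^j$. Independently, the union contains $i$ with probability $1/2$. When both happen, the union contains a member of $\mathcal A_0$. Thus
$$\beta=\mu(\mathcal N)\ge\frac{(\varepsilon/4)^j}{16k}.$$
The lemma follows because $j=O(\varepsilon^{-1}\log k)$ and $\varepsilon\ge2/k$. ∎

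## 8. Proof of Theorem 1.2

**Part (i).** Fix a sufficiently large absolute constant $C_2$, and then a sufficiently large $k_0$.

First let $k\ge k_0$. By decreasing $n$, we may assume that
$$n=2k+\lceil C_2k^{3/4}(\log k)^{1/4}\rceil\le3k.$$
Then Sections 5–7 apply, and
$$\varepsilon^4k\ge C_2^4\log k.\tag{13}$$
Suppose that $\alpha\ge\delta$ and $\alpha_0>0$. Then $\beta>0$. In (10), take
$$p=\min\Big\{\frac18,\ \frac{\varepsilon^2}{4C_1^2\beta^{1/3}}\Big\}.$$
With this choice $C_1\sqrt p\,\beta^{7/6}\le\varepsilon\beta/2$, so (10) yields
$$\frac{\varepsilon^2pk}{250}\le\log\frac{2C_1}\varepsilon+\log\frac1\beta.\tag{14}$$

If $p<1/8$, multiply (14) by $\beta^{1/3}$. Since $\beta^{1/3}\log(1/\beta)\le3$, we get $\varepsilon^4k=O(\log k)$. This contradicts (13) when $C_2$ is large.

If $p=1/8$, then (14) and Lemma 7.1 give $\varepsilon^3k=O(\log^2k)$. But (13) implies $\varepsilon^3k\ge k^{1/4}$. This is a contradiction when $k_0$ is large.

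So $\alpha\ge\delta$ forces $\alpha_0=0$. Then $\mathcal A$ is contained in the star of $\operatorname{supp}\nu$ at $o$. That star has measure at most $\delta$, so it equals $\mathcal A$ and $\alpha=\delta$.

Now let $2\le k<k_0$. Choose $C\ge C_2$ so large that (1) implies $n>k^3$ for all these $k$. If the members of $\mathcal A$ have a common element, the conclusion is immediate. Otherwise fix $A\in\mathcal A$, and for each $u\in A$ fix $A_u\in\mathcal A$ with $u\notin A_u$. Every member of $\mathcal A$ contains a pair $\{u,v\}$ with $u\in A$ and $v\in A_u$. By Lemma 2.1(a),
$$\nu(\mathcal A)\le k^2\,\frac{k-1}{n-1}\,\delta<\delta.$$

**Part (ii).** If $n>3k$, then
$$n-2k\ge\max\{k,K\sqrt k\}\ge K^{1/3}k^{5/6},$$
so part (i) applies when $K$ is large.

Otherwise, for $K\ge2$, Sections 5 and 6 apply with $\varepsilon^2k\ge K^2$. We may assume that $\alpha\ge\delta$. Proposition 5.1(iv) gives
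$$\mathbb E\big[M_h1\{\mathbf B\in\mathcal A\}\big]\le12\sqrt{p\delta\alpha}\le12\sqrt p\,\alpha.$$
Then (8) yields
$$\big(1-24\sqrt p-12e^{-pK^2/250}\big)\,\alpha\le\delta.$$
Choose $p$ small in terms of $\xi$, and then choose $K$ large. ∎
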